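\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title[Coding circuit decompositions]{Coding circuit decompositions: application to the Poisson--Dirichlet law on the discrete torus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Eulerian circuit, loop model, Poisson--Dirichlet law, cyclic lemma, exchangeability.}
\subjclass[2020]{60C05, 05C45, 82B20}

\begin{document}

\begin{abstract}
We code the circuit decompositions of an Eulerian digraph by one list per vertex, as a multitype forest is coded by one walk per type, and count them by a determinant, as in the multivariate cyclic lemma. We apply this to the discrete torus in any dimension $d\ge3$, its edges being used either once in each direction or once altogether. In both cases we obtain the joint law of the lengths in a decomposition into macroscopic circuits. It is Poisson--Dirichlet, with the parameters $1$ and $1/2$ predicted for oriented and unoriented loop models. We also show that the long excursions of a uniform Eulerian circuit from a vertex have a Dirichlet law.
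\end{abstract}

\maketitle

\section{Introduction}

Take a graph with a single vertex and $M$ arcs. A decomposition of its arcs into circuits is a permutation of $M$ points, and its Eulerian circuits are the $(M-1)!$ cyclic permutations. For $k\ge1$, set
\[
\Delta_k=\{x\in(0,1]^k:x_1+\dots+x_k=1\},\qquad \rho_k(dx)=\frac{dx_2\cdots dx_k}{k!\,x_1\cdots x_k},
\]
where $\rho_1$ is the unit mass at $1$. A \emph{test function} is a symmetric continuous function with compact support in $\Delta_k$. Cauchy's formula for the number of permutations of a given cycle type has the following classical consequence.

\begin{thm}[Cauchy]\label{cauchy}
For every test function $F$ on $\Delta_k$,
\[
\lim_{M\to\infty}\frac1{(M-1)!}\sum F\Big(\frac{|\ell_1|}M,\dots,\frac{|\ell_k|}M\Big)=\rho_k(F),
\]
where the sum is over the permutations of $M$ points with exactly $k$ cycles $\ell_1,\dots,\ell_k$.
\end{thm}

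If each cycle is given a weight $\theta$, the ranked and rescaled lengths converge to the Poisson--Dirichlet law $\mathrm{PD}(\theta)$, see \cite{abt}. The long loops of lattice loop models are expected to obey the same laws as soon as $d\ge3$, with $\theta=\lambda$ for oriented loops of weight $\lambda$ and $\theta=\lambda/2$ for unoriented ones. This conjecture goes back to \cite{guw,glu}, and to \cite{ncsos} for models in which the loops use every edge. The heuristic reason is that two long loops should touch a number of times proportional to the product of their lengths, as if there were no geometry.

The aim of this paper is to prove this prediction for the decompositions of the torus into long circuits, in every dimension $d\ge3$. The heuristic will be established along the way, as a consequence of Theorem \ref{times}.

We first fix some notation. Throughout, $d\ge3$ and $\mathbb T_N=(\Z/N\Z)^d$ with $N\ge3$. In the \emph{oriented model}, each edge of $\mathbb T_N$ is replaced by two opposite arcs, and circuits are directed closed trails. We then set $D=2d$ and $\vartheta=1$. In the \emph{unoriented model}, circuits are closed trails of $\mathbb T_N$, taken up to reversal, and we set $D=d$ and $\vartheta=1/2$. In both models there are $M=DN^d$ arcs or edges, and a \emph{decomposition} is a partition of them into circuits. Let $\mathcal E_N$ be the number of Eulerian circuits, that is, of decompositions into one circuit.

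Let us recall what is known. The Poisson--Dirichlet law was proved on the complete graph by Schramm \cite{sc}, and in an unoriented setting in \cite{bklm}. It also holds for the spatial permutations related to the ideal Bose gas \cite{bu} and for decompositions of de Bruijn graphs \cite{ach}. On the lattice, the work of Elboim and Sly on the interchange process \cite{es} requires $d\ge5$. For $d\ge3$, reflection positivity gives the existence of macroscopic loops in several models \cite{qt,ktw}.

The study of the uniform Eulerian circuit of the oriented torus was proposed by Aldous and Yu \cite{ay}. They conjectured that for $d\ge3$ its excursions from a vertex are either bounded or macroscopic. In the unoriented model there is no analogue of the BEST formula, and counting the Eulerian circuits of a general undirected graph is \#P-complete \cite{bw}. To our knowledge, the law of the long circuits had not been determined in either model. Theorem \ref{cauchy} extends as follows.

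\begin{thm}\label{main}
In both models, for every $k\ge1$ and every test function $F$ on $\Delta_k$,
\[
\lim_{N\to\infty}\frac1{\mathcal E_N}\sum F\Big(\frac{|\ell_1|}M,\dots,\frac{|\ell_k|}M\Big)=\vartheta^{k-1}\rho_k(F),
\]
where the sum is over the decompositions into exactly $k$ circuits $\ell_1,\dots,\ell_k$.
\end{thm}

\begin{corollary}\label{pd}
Let $\lambda>0$. Among the decompositions with no circuit shorter than $\eps M$, choose one with probability proportional to $\lambda^{\#\{\mathrm{circuits}\}}$. As $N\to\infty$ and then $\eps\to0$, its ranked lengths, divided by $M$, converge in law to $\mathrm{PD}(\lambda)$ in the oriented model and to $\mathrm{PD}(\lambda/2)$ in the unoriented model.
\end{corollary}

The exclusion of short circuits is essential to our method. We say nothing about the models in which they keep a positive weight.

The same proof describes a single circuit. Its visits to the origin cut it into $D$ excursions.

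\begin{thm}\label{excursions}
In either model, choose an Eulerian circuit uniformly, and let $S_N$ be the number of its excursions which are longer than $\sqrt M$. The lengths of the other excursions are tight, and $\liminf\PP(S_N\ge2)>0$. If $L_1,\dots,L_{S_N}$ are the lengths of the long excursions, then for every $k$ and every symmetric continuous function $F$ on $[0,1]^k$,
\[
\E\Big[F\Big(\frac{L_1}M,\dots,\frac{L_k}M\Big);S_N=k\Big]-\PP(S_N=k)\,\E[F(U)]\longrightarrow0,
\]
where $U$ is uniform on $\Delta_k$.
\end{thm}

The dichotomy of Aldous and Yu is needed as a step, so we include a proof of it. The point of Theorem \ref{excursions} is the limit law, and its validity in the unoriented model.

Our coding parallels that of Chaumont and Liu \cite{cl}. They read a multitype forest type by type, which turns it into cyclically exchangeable sequences. These sequences code a forest when a minimality condition holds, and the probability of this condition is a determinant. Here the types are the vertices of the torus. The determinant gives exactly the number of decompositions in which every circuit carries one of a few marks. We then account for this number, first with short circuits and then with long ones, and find that nothing is left over. What makes the count of long circuits possible is Lemma \ref{exchange}: two pieces of the circuit which touch can exchange their times of passage without any local change. The coding holds for every Eulerian digraph, so the unoriented model is reached by conditioning on the orientation of the edges.

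The paper proceeds as follows. Section \ref{det} is deterministic. It introduces wirings in Subsection \ref{space} and codes them in Subsection \ref{coding}. Section \ref{random} describes the uniform Eulerian circuit in Theorem \ref{times} and derives the results above. It relies on Lemmas \ref{short} and \ref{exchange}, which are proved in Section \ref{annex}.

\section{Circuit decompositions}\label{det}

\subsection{The space of wirings}\label{space}

Let $\Gamma$ be a finite digraph in which each vertex $v$ has $n_v\ge1$ incoming and $n_v$ outgoing arcs. An arc $e$ goes from its tail $e^-$ to its head $e^+$. A \emph{wiring} is a permutation $\omega$ of the arcs such that $(\omega e)^-=e^+$ for all $e$. It amounts to a bijection between incoming and outgoing arcs at each vertex, so there are $\prod_vn_v!$ wirings. Their cycles are the circuits of a decomposition. A \emph{tour} is a wiring with one cycle.

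A \emph{contact} is an ordered pair $(e,f)$ of distinct arcs with the same tail. The \emph{switch} at $(e,f)$ is the involution $\omega\mapsto(e\,f)\circ\omega$ of the set of wirings. If $e$ and $f$ are in different cycles, it merges them. If $f=\omega^ke$ with $k\ge1$ minimal, we call
\[
\xi=\{e,\omega e,\dots,\omega^{k-1}e\}
\]
the \emph{loop} of the contact, and the switch cuts $\xi$ off as a separate cycle. Several loops are \emph{separated} if the sets $\xi\cup\{f\}$ are disjoint. They can then be cut off simultaneously.

For disjoint sets of arcs $\xi,\xi'$, let $c(\xi,\xi')$ be the number of contacts in $\xi\times\xi'$, and let $c(\xi)=c(\xi,\xi^c)$. A wiring with a distinguished cycle $\xi$ arises in exactly $c(\xi)$ ways by cutting off a loop, since the switch is an involution.

Let $A$ be a nonempty set of arcs, called \emph{marks}, and let $\Omega_A$ be the set of wirings in which every cycle contains a mark. Cutting just before each mark splits $\omega\in\Omega_A$ into \emph{segments}. We denote by $s(e)$ the mark which begins the segment containing $e$.

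\subsection{Coding wirings}\label{coding}

Fix an order on $A$ and run through the segments of $\omega\in\Omega_A$ in this order. At each vertex $v$, list the outgoing arcs in the order in which they are used to leave $v$. A mark is listed at the end of the segment which precedes it. Set
\[
K_A(u,v)=n_u\one_{\{u=v\}}-\#\{\text{arcs from $u$ to $v$ which are not in }A\}.
\]

\begin{proposition}\label{code}
This coding is a bijection from $\Omega_A$ onto the families of lists such that, from any vertex, following the last arcs of the lists leads to a mark. Consequently,
\begin{equation}\label{count}
|\Omega_A|=\det K_A\,\prod_v(n_v-1)!\,.
\end{equation}
\end{proposition}

In the language of \cite{cl}, a segment is a tree without branching, whose individuals are visits and whose types are vertices. The list at $v$ is the coding sequence of type $v$. The lists code a wiring when $(n_v)$ is the smallest solution of the associated system. By the Multivariate Cyclic Lemma \cite[Lemma 3.3]{cl}, this happens for $\det K_A$ of their $\prod_vn_v$ cyclic shifts. In this special case the statement is also a form of the BEST theorem \cite{ab}, see \cite{hlt}. We recall the argument, because the last arcs will be needed.

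\begin{proof}
Given any lists, start from the head of the first mark and always leave by the first unused arc, until a mark is taken. Do the same from each of the other marks. The procedure is never blocked, since degrees are balanced, and each mark ends one run. It produces an element of $\Omega_A$ exactly when it uses all the arcs.

If it does, the times of last exit increase along unmarked last arcs, so these arcs form no cycle. If it does not, the last arc of some list is unused. This arc is not a mark, and by balance the last arc at its head is unused too. Following last arcs then never leads to a mark.

By the matrix-tree theorem \cite{tu}, the number of admissible choices of last arcs is $\det K_A$.
\end{proof}

We shall use two other forms of \eqref{count}. If $K_A$ is invertible and $a\notin A$, then
\begin{equation}\label{rankone}
|\Omega_{A\cup\{a\}}|=|\Omega_A|\,\big(1+K_A^{-1}(a^+,a^-)\big).
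\end{equation}
Next, let $P(e,f)=\one_{\{e^+=f^-\}}/n_{f^-}$, and let a subscript denote a principal submatrix of a matrix indexed by arcs. The identity $\det(I-XX')=\det(I-X'X)$ gives
\begin{equation}\label{arcs}
|\Omega_A|\Big/\prod_vn_v!=\det\,(I-P)_{A^c}.
\end{equation}

Now let $\Gamma$ be connected, with $M$ arcs and $n_v=D$ for all $v$. Write $\nu$ for the counting measure on wirings divided by the number of tours. Let $p$ be the transition matrix of the random walk on the vertices, which is doubly stochastic. Let $Z$ be the inverse of $I-p$ on functions with mean zero, extended by $0$ on constants. With $J$ the all-ones matrix, a direct multiplication shows that
\[
Y:=(I-P+J/M)^{-1}\quad\text{is given by}\quad Y(e,f)=\one_{\{e=f\}}+Z(e^+,f^-)/D .
\]
If $\sigma$ prescribes the wiring on a set $W$ of vertices, let $P+R_\sigma$ be the matrix $P$ in which the rows of the arcs entering $W$ are replaced by those of $\sigma$.

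\begin{corollary}\label{exact}
\emph{(i)} $\nu(\Omega_A)$ is the sum of the entries of the adjugate of $Y_A$.

\emph{(ii)} Let $\varphi$ be a function on the arcs with sum zero, and let $\varphi(\ell)=\sum_{e\in\ell}\varphi(e)$. The $\nu$-integral of $\varphi(\ell)^2$ over the wirings with exactly two cycles $\ell,\ell'$ equals $\langle\varphi,Y\varphi\rangle-\frac12\|\varphi\|^2$.

\emph{(iii)} The proportion of tours which agree with $\sigma$ on $W$ is $(D!)^{-|W|}\det(I-R_\sigma Y)$.
\end{corollary}

\begin{proof}
If an $M\times M$ matrix $Q$ has zero row and column sums, all its cofactors equal $\det(Q+J/M)/M$. By \eqref{arcs} with one mark, this cofactor for $Q=I-P$ is the proportion of tours among wirings.

For (i), apply Jacobi's identity for complementary minors to $I-P+zJ/M$. This matrix has inverse $Y+(1/z-1)J/M$ and determinant $z/\det Y$. Then let $z\to0$.

For (ii), let $e\ne f$. By (i),
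\[
1+\nu(\text{two cycles, separating $e$ from }f)=Y(e,e)+Y(f,f)-Y(e,f)-Y(f,e).
\]
Multiply by $\varphi(e)\varphi(f)$, sum over $e\ne f$, and use $\varphi(\ell')=-\varphi(\ell)$.

For (iii), split each vertex of $W$ into $D$ vertices of degree one according to $\sigma$. This replaces $P$ by the doubly stochastic matrix $P+R_\sigma$, and it remains to compare the cofactors.
\end{proof}

\section{Random Eulerian circuits}\label{random}

We treat the two models together. Choose an Eulerian circuit uniformly, and in the unoriented model give it a uniform direction. Let $\Gamma_N$ be the digraph formed by the arcs it uses and let $\omega_N$ be the corresponding tour. The law of $(\Gamma_N,\omega_N)$ is translation invariant, and given $\Gamma_N$, the tour $\omega_N$ is uniform. Every vertex has $D$ outgoing arcs, every edge carries an arc, and $(p+p^{T})/2$ is the transition matrix of simple random walk.

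For a function $F$ on $\Delta_k$, let $\nu[F]$ be the $\nu$-integral of $F(|\ell_1|/M,\dots,|\ell_k|/M)$ over the wirings of $\Gamma_N$ with $k$ cycles. An unoriented decomposition into $k$ circuits has $2^k$ orientations, and the law of $\Gamma_N$ is proportional to its number of tours. In both models, Theorem \ref{main} therefore amounts to
\begin{equation}\label{goal}
\E\,\nu[F]\longrightarrow\rho_k(F).
\end{equation}
The transience of the lattice enters through the next lemma.

\begin{lemma}\label{green}
There is a bounded nonincreasing function $\gamma$, tending to $0$ at infinity, such that $|Z(x,y)|\le\gamma(|x-y|)$ for all $N$ and all values of $\Gamma_N$. If $\Gamma_N$ converges locally to a digraph $\Gamma$ on $\Z^d$, then $Z(x,y)$ converges to the Green function $G(x,y)$ of the walk on $\Gamma$.
\end{lemma}

\begin{proof}
This is Nash's argument \cite{na}. The form $\mathcal D(f)=\langle f,(I-p)f\rangle$ is that of simple random walk. If $f$ has mean zero, splitting its Fourier expansion at frequency $r$ gives
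\[
\|f\|_2^2\le Cr^d\|f\|_1^2+Cr^{-2}\mathcal D(f)\quad\text{for all }r>0,
\]
and hence $\|f\|_2^{2+4/d}\le C\mathcal D(f)\|f\|_1^{4/d}$.

The semigroup $q_t=e^{-t(I-p)}$ contracts $\ell^1$, and $\frac{d}{dt}\|q_tf\|_2^2=-2\mathcal D(q_tf)$. So $\|q_tf\|_2\le Ct^{-d/4}\|f\|_1$. The same holds for the adjoint, whence
\begin{equation}\label{nash}
|q_t(x,y)-N^{-d}|\le Ct^{-d/2}.
\end{equation}
Now $Z=\int_0^\infty(q_t-N^{-d})\,dt$. By \eqref{nash}, the integral over $t>T$ is uniformly small for large $T$. Up to time $T$, the walk makes a Poisson number of nearest-neighbour steps. Both claims follow.
\end{proof}

Let $g=M^{-1}\sum_eZ(e^+,e^-)/D$, a bounded function of $\Gamma_N$. Let $A$ consist of $j$ independent uniform arcs of $\Gamma_N$, and let $\E_A$ be the average over them. By Lemma \ref{green}, the entries of $Y_A$ are bounded, and those off the diagonal tend to $0$ in probability. Corollary \ref{exact}(i) gives, uniformly in $\Gamma_N$,
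\begin{equation}\label{marks}
\nu(\Omega_A)\le C_j,\qquad \E_A\,\nu(\Omega_A)=j(1+g)^{j-1}+o(1).
\end{equation}
Since $\nu(\Omega_A)\ge1$, the case $j=2$ shows that $1+g>0$ for large $N$.

We now pass to infinite volume. Let $c_1$ be a uniform arc of $\Gamma_N$, and define the \emph{time} of the arc $e=\omega_N^kc_1$ as $t_N(e)=k/M\in\mathbb R/\Z$. Look at $(\Gamma_N,\omega_N,t_N)$ from the origin, and also from an independent uniform vertex $u$. By compactness, every subsequence has a further one along which these two views converge jointly in law, locally, to
\[
(\Gamma,\omega,t)\quad\text{and}\quad(\Gamma',\omega',t'),
\]
which live on two copies of $\Z^d$. It suffices to prove our results along such a subsequence, and we fix one.

The wiring $\omega$ has no finite cycle. Its orbits are called \emph{strands}, and $t$ is constant on each of them. Moreover, $t(e)\neq t'(y)$ a.s.\ for all arcs $e,y$, because $t_N(u+y)$ takes any given value with conditional probability at most $N^{-d}$.

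For a cube $V\subset\Z^d$, contract the complement of $V$ in $\Gamma$ to one vertex $\partial$, and let $A_V$ be the set of arcs joining $V$ and $\partial$. Let $\mu_V$ be the uniform law on $\Omega_{A_V}$, and let $G_V$ be the Green function of the walk killed outside $V$. Using \eqref{arcs} as in Corollary \ref{exact}(iii), the $\mu_V$-probability of $\sigma$ is given by the formula of that corollary, with $G_V$ in place of $Z$. Both $G_V$ and $Z$ converge to $G$. Hence
\begin{equation}\label{wired}
\text{given $\Gamma$, the law of $\omega$ is the limit of $\mu_V$ as $V\uparrow\Z^d$.}
\end{equation}

Let $B_r$ be the set of arcs with tail in $[-r,r]^d$, and let $w_r^2=\sum_\alpha(|\alpha\cap B_r|/|B_r|)^2$, the sum being over the strands.

\begin{lemma}\label{thin}
We have $\E[w_r^2]\to0$. In particular, there are a.s.\ infinitely many strands.
\end{lemma}

\begin{proof}
Let $e\neq f$ be arcs inside $V$, and put $A=A_V\cup\{e,f\}$. Exchange the heads of $e$ and $f$, so that $f$ becomes an arc $\tilde f$ from $f^-$ to $e^+$. The wirings of $\Omega_A$ in which the segment of $e$ is followed by $f$ become those in which $\tilde f$ is the only mark on its cycle.

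Removing the mark on $\tilde f$ decreases the entry $(f^-,e^+)$ of $K_A$ by one. By \eqref{count}, the number of these wirings is therefore $|\Omega_A|K_A^{-1}(e^+,f^-)$. Now $K_A^{-1}\le G/D$ entrywise, since $DK_A^{-1}$ is the Green function of a killed walk. Also $|\Omega_A|\le C|\Omega_{A_V}|$ by \eqref{rankone}. So \eqref{wired} gives
\[
\PP(f=\omega^ke\text{ for some }k\ge1\mid\Gamma)\le C\gamma(|e^+-f^-|).
\]
Average this over $e,f\in B_r$.
\end{proof}

For $m\ge1$, set
\[
\Phi_m=\frac1M\sum_{\xi:\,|\xi|\le m}\frac{|\xi|}{c(\xi)},
\]
the sum being over the loops of $\omega_N$. The next lemma says that short loops account for the whole of $g$. It is proved in Section \ref{annex}.

\begin{lemma}\label{short}
$\displaystyle\liminf_{m\to\infty}\ \liminf_{N\to\infty}\ \E[\Phi_m-g]\ge0$.
\end{lemma}

\begin{proposition}\label{gap}
\emph{(i)} $\displaystyle\lim_{m\to\infty}\limsup_{N\to\infty}\E\big|\E[\Phi_m\mid\Gamma_N]-g\big|=0$.

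\emph{(ii)} Almost surely, distinct strands have distinct times.
\end{proposition}

\begin{proof}
Fix $j$, $m$ and $\eps<1/(2j)$. Give a loop $\xi$ the weight $w(\xi)=|\xi|/c(\xi)$ if $|\xi|\le m$, and $w(\xi)=1/D$ if $m<|\xi|\le\eps M$. In both cases $w(\xi)\le\min(m,|\xi|/c(\xi))$. If $I$ is the number of loops of the second kind, then
\[
\Phi:=\frac1M\sum_{|\xi|\le\eps M}w(\xi)=\Phi_m+\frac I{DM}\le Dm .
\]
Cut off $i\le j$ separated loops $\xi_1,\dots,\xi_i$ of length at most $\eps M$ from a tour. The rest of the tour is the only cycle longer than $M/2$, and a given result arises from at most $i!\prod_l c(\xi_l)$ ordered choices. Now throw $j+1$ uniform marks. With probability at least
\[
(1-j\eps)^{j+1}\frac{j!}{(j-i)!}\prod_{l=1}^i\frac{|\xi_l|}M,
\]
each $\xi_l$ receives one of the last $j$ marks and all other marks fall on the long cycle.

Two of these loops are separated unless they start within $\eps M$ steps of each other, and each arc starts $D-1$ loops. So the tuples which are not separated contribute $O(\eps)$ to $\Phi^i$. Summing over $i$ and using \eqref{marks}, we get
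\[
\E\big[(1+\Phi)^j\mid\Gamma_N\big]\le(j+1)(1+g)^j+C_{j,m}\,\eps+o(1).
\]
Apply Jensen's inequality and take $j$-th roots. Given $\delta>0$ and $m$, choose $j$ large and then $\eps$ small. For large $N$ we obtain $\E[\Phi\mid\Gamma_N]\le g+\delta$, uniformly in $\Gamma_N$. Together with Lemma \ref{short}, this proves (i). It also shows that $\E[I]/M\to0$ as $N\to\infty$, then $\eps\to0$, then $m\to\infty$. By translation invariance, in the same limit,
\begin{equation}\label{nomid}
\PP(\text{a loop of length in $(m,\eps M]$ starts at a given vertex})\to0 .
\end{equation}

For (ii), fix a cube $W$ of side at least $2$. The visits to $W$ cut the circuit into at most $D|W|$ \emph{bridges}. We claim that \eqref{nomid} also holds for bridges. Suppose that a bridge from $x$ to $y$ has length in $(m,\eps M]$. Close it by the path from $y$ to $x$ in $W$ which adjusts the coordinates one after the other.

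Removing this path does not disconnect $W$. In the oriented model, this is because the reverse arcs remain. In the unoriented model, suppose that a nonempty edge cut of $W$ is contained in the path, and consider its first edge. This edge lies in at least two unit squares of $W$, and each of them must contain another edge of the cut. But at most one of them contains a later edge of the path, a contradiction.

The remaining bridges thus form a connected Eulerian graph on $W$. We can rearrange them into an Eulerian circuit of the torus in which the closed bridge is a loop, of length in $(m,\eps M+|W|]$. Only the connections at the vertices of $W$ have changed, so this map has a bounded number of preimages, and the claim follows from \eqref{nomid}.

Two arcs with tails in $W$ are joined along the tour by at most $D|W|$ bridges. So with probability tending to $1$ in the above limit, their distance along the tour is at most $D|W|m$ or larger than $\eps M$. This is (ii).
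\end{proof}

The following lemma is the main step. It is also proved in Section \ref{annex}.

\begin{lemma}[Exchange Lemma]\label{exchange}
Let $e,f$ be oriented edges of the first copy of $\Z^d$ with the same tail. Let $y_1,\dots,y_l$ be oriented edges of either copy, and let $t(y)$ be the vector of their times. Let $\mathcal C$ be an event depending on $(\Gamma,\omega,\Gamma',\omega')$ in bounded cubes, on which all these edges are arcs. If $F(a,b,z_1,\dots,z_l)$ is continuous, and vanishes whenever $a=b$ or $\{a,b\}$ meets $\{z_1,\dots,z_l\}$, then
\[
\E[F(t(e),t(f),t(y));\mathcal C]=\E[F(t(f),t(e),t(y));\mathcal C].
\]
\end{lemma}

\begin{thm}\label{times}
Given $\mathcal F=\sigma(\Gamma,\omega,\Gamma',\omega',t')$, the times of the strands of $\omega$ are independent and uniform on $\mathbb R/\Z$.
\end{thm}

\begin{proof}
Say that two strands \emph{touch} if they visit a common vertex. By Proposition \ref{gap}(ii), Lemma \ref{exchange} shows that the conditional law of the times is invariant under the transposition of two touching strands. Any two strands are linked by a chain of touching strands, so the times are exchangeable given $\mathcal F$. There are infinitely many strands. By de Finetti's theorem, their times are conditionally independent with a common random law $\mathfrak m$, which has no atom.

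It remains to identify $\mathfrak m$. Let $(e,f)$ be a contact at a fixed position, and let $\xi$ be its loop in $\omega_N$. The switch at $(e,f)$ maps tours injectively to wirings with two cycles, one of which is $\xi$. Corollary \ref{exact}(ii) with $\varphi=\one_{B_r}/|B_r|-1/M$ and Lemma \ref{green} give
\[
\E\Big[\Big(\frac{|\xi\cap B_r|}{|B_r|}-\frac{|\xi|}M\Big)^2\Bigm|\Gamma_N\Big]\le\delta_r,
\]
where $\delta_r$ is deterministic, does not depend on $N$, and tends to $0$.

Let $N\to\infty$, and work on the event that $e$ and $f$ are arcs on distinct strands. Let $\mathcal I$ be the open interval of the circle from $t(e)$ to $t(f)$, and let $\psi_r$ be the proportion of the arcs of $B_r$ whose time is in $\mathcal I$. Then $|\xi|/M\to|\mathcal I|$. An arc outside the strands of $e$ and $f$ belongs to $\xi$ in the limit exactly when its time is in $\mathcal I$. Hence
\[
\|\psi_r-|\mathcal I|\|_2\le\sqrt{\delta_r}+2\|w_r\|_2 .
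\]
On the other hand, given $\mathcal F$, $\mathfrak m$, $t(e)$ and $t(f)$, the variable $\psi_r$ is a weighted sum of independent Bernoulli variables with mean $\mathfrak m(\mathcal I)$. So $\|\psi_r-\mathfrak m(\mathcal I)\|_2\le3\|w_r\|_2$. By Lemma \ref{thin}, $\mathfrak m(\mathcal I)=|\mathcal I|$ a.s.

A contact between distinct strands exists a.s. Thus, for $\mathfrak m\otimes\mathfrak m$-almost every $(a,b)$, the interval from $a$ to $b$ has $\mathfrak m$-measure $b-a$ modulo $1$. For fixed $a$ and for $b$ with law $\mathfrak m$, this measure is uniform on $[0,1]$, since $\mathfrak m$ has no atom. So $\mathfrak m$ is the Lebesgue measure.
\end{proof}

\noindent{\bf Proof of Theorem \ref{excursions}.}
Assume, by Skorokhod's representation, that the convergence is almost sure. Let $S$ be the number of strands through the origin. Two visits to the origin on the same strand remain a bounded number of steps apart. The times of the $S$ strands are independent and uniform, by Theorem \ref{times}. So $S_N\to S$, the short excursions remain bounded, and the long ones, divided by $M$, converge to the spacings of $S$ uniform points on the circle. These spacings are uniform on $\Delta_S$, up to their order. Finally $\PP(S\ge2)>0$, because some distinct strands touch and the law of $\omega$ is translation invariant. \qed

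\medskip

\noindent{\bf Proof of Theorem \ref{main}.}
We prove \eqref{goal} for $F\ge0$, in three steps.

\emph{Contacts.} Let $\Lambda_N=M^{-1}\sum\delta_{(t_N(e),t_N(f))}$, the sum being over all contacts. Let $\phi$ be continuous on $(\mathbb R/\Z)^2$, vanishing near the diagonal, with integral zero. Let $a_v$ be the sum of $\phi(t_N(e),t_N(f))$ over the contacts at $v$. Then $\E[\Lambda_N(\phi)^2]=D^{-2}\E[a_0a_u]$.

In the limit, $a_u$ is $\mathcal F$-measurable and $a_0$ has conditional mean zero, by Theorem \ref{times}. So $\Lambda_N(\phi)\to0$ in $L^2$. Along a further subsequence, $\Lambda_N$ converges, jointly with the two views, to a measure which equals $\kappa$ times the Lebesgue measure off the diagonal, where $\kappa$ is random. On the event $\{\kappa=0\}$, translation invariance would force $t(e)=t(f)$ at every contact of $\Gamma$. Hence $\kappa>0$ a.s.

The marginals of $\Lambda_N$ are $D-1$ times the uniform law on the times. So, for disjoint intervals $\xi,\xi'$ of the tour, the contacts in $\xi\times\xi'$ whose times differ by less than $\eta$ number $O(\eta M+1)$. Using Skorokhod's representation, we conclude that uniformly over such intervals,
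\begin{equation}\label{contacts}
\frac{c(\xi,\xi')}M=\kappa\,\frac{|\xi|}M\,\frac{|\xi'|}M+o(1).
\end{equation}

\emph{Lower bound.} For $i\ge0$, consider the wirings with $i$ cycles of length at most $m$ and $k$ longer cycles. Let $\nu_i[F]$ be the $\nu$-integral over them of $F(x)\prod|\ell|/M$. Here the product is over the short cycles, and $x$ lists the lengths of the long cycles divided by their sum. For a test function $F$ and large $N$, we have $\nu_0[F]=\nu[F]$. We claim that for every test function $F\ge0$,
\begin{equation}\label{lower}
\E\,\nu_i[F]\ge\rho_k(F)\,\frac{\E[g^i]}{i!}-o(1),
\end{equation}
where $o(1)\to0$ as $N\to\infty$ and then $m\to\infty$.

Cut off $k-1$ separated loops $\xi_2,\dots,\xi_k$ from the tour, and call $\xi_1$ the remaining cycle. With its cycles so numbered, a given result arises in at most $\prod_{l\ge2}c(\xi_l,\xi_1)$ ways. Put $x_l=|\xi_l|/M$ and
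\[
X_N=\frac1{k!}\sum_{(\xi_2,\dots,\xi_k)}\frac{F(x)}{\prod_{l\ge2}c(\xi_l,\xi_1)} .
\]
This is an integral with respect to $\Lambda_N^{\otimes(k-1)}$. The Lebesgue measure on the endpoints of $k-1$ disjoint intervals of the circle induces the measure $x_1^{k-2}dx_2\cdots dx_k$ on their lengths. By \eqref{contacts},
\[
X_N\longrightarrow\frac1{k!}\int F(x)\,\frac{\kappa^{k-1}x_1^{k-2}}{\prod_{l\ge2}\kappa x_1x_l}\,dx_2\cdots dx_k=\rho_k(F)
\]
in probability. Note that the unknown $\kappa$ cancels.

Next cut off $i$ separated loops of length at most $m$ which, together with their contacts, avoid the contacts already used. These restrictions exclude $O(M^{i-1})$ tuples. Each short cycle $\ell$ can be put back in at most $c(\ell)$ ways. As $\Phi_m$ is bounded, we obtain
\[
\E\,\nu_i[F]\ge\rho_k(F)\,\E[\Phi_m^i]/i!-o(1)\quad\text{as }N\to\infty .
\]
Jensen's inequality given $\Gamma_N$ and Proposition \ref{gap}(i) yield \eqref{lower}.

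\emph{Upper bound.} For $x\in\Delta_h$, let $f_{j,h}(x)$ be the probability that $j$ independent samples from the distribution $x$ take all $h$ values. By Dirichlet's integral, a partition of the samples into blocks of sizes $b_1,\dots,b_h$ contributes $\prod(b_l-1)!/(j-1)!$ to $\rho_h(f_{j,h})$. Summing over the partitions counts the permutations of $j$ points, so
\[
\sum_h\rho_h(f_{j,h})=j .
\]
Now throw $k$ uniform marks, and keep only the cases in which each short cycle receives exactly one of them. This gives
\begin{equation}\label{total}
\E_A\,\nu(\Omega_A)\ge(1-o(1))\sum_{i,h}\frac{k!}{(k-i)!}\,\nu_i[f_{k-i,h}].
\end{equation}
By \eqref{lower} and monotone approximation by test functions, the expectation of the right side is at least
\[
\E\sum_i\binom ki(k-i)g^i-o(1)=\E[k(1+g)^{k-1}]-o(1).
\]
By \eqref{marks}, this already equals the expectation of the left side, up to $o(1)$.

Since $f_{k,k}>0$ on $\Delta_k$, we may scale $F$ so that $F\le f_{k,k}$. In \eqref{total}, write $\nu_0[f_{k,k}]=\nu_0[F]+\nu_0[f_{k,k}-F]$, and apply \eqref{lower} to every term except $\nu_0[F]$. We get $\limsup\E\,\nu[F]\le\rho_k(F)$. With \eqref{lower} for $i=0$, this proves \eqref{goal}. \qed

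\medskip

\noindent{\bf Proof of Corollary \ref{pd}.}
Let $\theta=\lambda\vartheta$. By Theorem \ref{main}, as $N\to\infty$ the law of the lengths converges to the law proportional to $\sum_k\theta^k\rho_k$, restricted to $\{\min_l x_l\ge\eps\}$.

Let $H=\sum_{k\ge0}\frac{\theta^k}{k!}(\one_{\{x\ge1\}}dx/x)^{*k}$, and let $h$ be its density on $(0,\infty)$. The Laplace transform of $H$ at $z$ is $\exp(\theta\int_1^\infty e^{-zx}dx/x)$, which is equivalent to $Cz^{-\theta}$ as $z\to0$. Karamata's theorem gives $H([0,y])\sim C'y^\theta$. Since $yh(y)=\theta H([0,y-1])$, the function $h$ is equivalent to a multiple of $y^{\theta-1}$.

Under the limit law, a size-biased length $x$ has density $\theta h((1-x)/\eps)/h(1/\eps)$ on $[\eps,1)$. This tends to $\theta(1-x)^{\theta-1}$, which has total mass $1$. Given $x$, the other lengths, divided by $1-x$, have a law of the same form, with $\eps/(1-x)$ in place of $\eps$. By induction we obtain the stick-breaking construction of $\mathrm{PD}(\theta)$. \qed

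\section{Proof of Lemmas \ref{short} and \ref{exchange}}\label{annex}

\noindent{\bf Proof of Lemma \ref{short}.}
The last arcs of Proposition \ref{code} reduce the lemma to a property of spanning forests. Chan \cite{ch} uses a reduction of the same kind for rotor walks.

Let $V=V_R$ be a cube of side $R$, placed uniformly among those which contain $0$. A \emph{forest} with a given set of roots is a choice of one outgoing arc at each other vertex of $V$, forming no cycle. The head of the arc chosen at $x$ is the parent of $x$. By Wilson's theorem \cite{wi}, the path from $x$ in a uniform forest is the loop erasure of the walk on $\Gamma$ started at $x$ and stopped at the roots. In particular, given $\Gamma$, it contains $y$ with probability at most $\gamma(|x-y|)$.

\begin{lemma}\label{oneend}
Let $T$ be the tree of $0$ in a uniform forest with roots $0$ and $\partial$. Along a suitable sequence of values of $R$, we have $\lim_{k\to\infty}\limsup_R\PP(|T|\ge k)=0$.
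\end{lemma}

In the oriented model this follows from the fact that the trees of the wired spanning forest have one end, see \cite{blps,lms}. In the unoriented model the walk is not reversible. We adapt the redirection argument of Hutchcroft \cite{hu}.

\begin{proof}
First let $\mathbf f_R$ be a uniform forest with the single root $\partial$. Along a subsequence, $(\Gamma,\mathbf f_R)$ converges locally to a translation invariant pair $(\Gamma,\mathbf f)$. Call a vertex \emph{heavy} if it has infinitely many descendants in $\mathbf f$. We show that there is none.

A heavy vertex has a heavy parent and at least one heavy child. By translation invariance, the expected number of heavy children of $0$ is $\PP(0\text{ is heavy})$. So each heavy vertex has exactly one heavy child, and the heavy vertices form disjoint doubly infinite paths, which we call \emph{trunks}.

Suppose that trunks exist with positive probability. Let $X$ be the continuous-time walk on $\Gamma$ started at $0$, independent of $\mathbf f$ given $\Gamma$. Since $p$ is doubly stochastic, $(\Gamma,\mathbf f)$ seen from $X_s$ is stationary. By the mean ergodic theorem, the Ces\`aro limit of $\PP(0\text{ and }X_s\text{ are heavy})$ is positive. The probability that they lie on the same trunk is at most $2\E\,\gamma(|X_s|)$, which tends to $0$ by \eqref{nash}.

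There is therefore a fixed simple path $x_0,\dots,x_l$ with the following property. With positive probability, it is directed in $\Gamma$, its ends lie on distinct trunks, and its other vertices are not heavy.

Return to $\mathbf f_R$. There is $c>0$ such that, for every $k$ and all large $R$, the following holds with probability at least $c$:
\begin{itemize}
\item the path $x_0,\dots,x_l$ is directed in $\Gamma$;
\item each of $x_0$ and $x_l$ has a chain of $k$ descendants which avoids this path;
\item the path of $\mathbf f_R$ from $x_l$ to $\partial$ avoids $x_0,\dots,x_{l-1}$.
\end{itemize}
For the last point, a bounded number of steps is handled by local convergence. A later visit would force the walk from $x_l$ to come back from far away, which has small probability by Lemma \ref{green}.

On this event, make $x_{i+1}$ the parent of $x_i$ for $0\le i<l$. The result is a forest in which $x_l$ has two children with at least $k-1$ descendants each, and it has at most $D^l$ preimages. Letting $R$ and then $k$ tend to infinity, we find that $x_l$ has two heavy children with positive probability. This is a contradiction.

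Now take the roots $0$ and $\partial$. Given $r$, choose a simple directed path of $\Gamma$ from $0$ to a vertex $x$ at distance $r$, within the ball of radius $r$. We have $\PP(x\in T)\le\gamma(r)$. If $x\notin T$, redirect the arcs along this path up to its first vertex outside $T$. We obtain a forest rooted at $\partial$, in which all of $T$ descends from that vertex.

This map has at most $C_r$ preimages. By the matrix-tree theorem, the number of forests with roots $0$ and $\partial$ is $G_V(0,0)/D\ge1/D$ times the number of those with root $\partial$. Hence
\[
\limsup_R\PP(|T|\ge k)\le\gamma(r)+C_r'\,\PP\big(\text{some $y$ with $|y|\le r$ has at least $k$ descendants in }\mathbf f\big).
\]
Let $k\to\infty$ and then $r\to\infty$.
\end{proof}

For an arc $a$ with tail $0$, let $\phi_m(a)$ be the sum of $1/c(\xi)$ over the loops $\xi$ which contain $a$ and have length at most $m$. This is a bounded local function of the wiring. By translation invariance,
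\[
\E[\Phi_m]=\frac1D\,\E\sum_{a^-=0}\phi_m(a),\qquad \E[g]\longrightarrow\frac1D\,\E\sum_{a^-=0}\frac{G(a^+,0)}D .
\]
By \eqref{wired}, we may compute the limit of the first quantity under $\mu_V$, with $V\uparrow\Z^d$.

Assume that $\partial$ is far from $0$. The set $\Omega^*=\Omega_{A_V\cup\{a\}}\setminus\Omega_{A_V}$ consists of the wirings with exactly one cycle $\ell$ avoiding $\partial$, this cycle passing through $a$. By \eqref{rankone},
\[
|\Omega^*|=|\Omega_{A_V}|\,G_V(a^+,0)/D .
\]
Each element of $\Omega^*$ arises in exactly $c(\ell)$ ways by cutting off a loop from an element of $\Omega_{A_V}$. So $|\Omega_{A_V}|\,\mu_V(\phi_m(a))$ is the number of elements of $\Omega^*$ with $|\ell|\le m$.

To bound the number of those with $|\ell|>m$, apply Proposition \ref{code} with the mark $a$ ranked last. The cycle $\ell$ is then the last segment. So $a$ is the last arc at $0$, and the last arc at every vertex of $\ell$ belongs to $\ell$. The last arcs thus form a forest with roots $0$ and $\partial$ in which $T$ contains all the vertices of $\ell$, and there are more than $m/D$ of these. Each forest corresponds to the same number of families of lists. Therefore
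\[
\mu_V(\phi_m(a))\ge\frac{G_V(a^+,0)}D-\frac{G_V(0,0)}D\,\PP(|T|>m/D\mid\Gamma,V).
\]
Sum over $a$, take expectations, and apply Lemma \ref{oneend}. \qed

\medskip

\noindent{\bf Proof of Lemma \ref{exchange}.}
Put $\tilde F(a,b,z)=F(a,b,z)-F(b,a,z)$. We must show that $\E[\tilde F(t(e),t(f),t(y));\mathcal C]=0$.

\emph{Replacing times by marks.} Add independent uniform arcs $c_2,\dots,c_j$ to $c_1$, and let $A=\{c_1,\dots,c_j\}$. With times taken in $[0,1)$, set
\[
\hat t(a)=\frac1j\,\#\{2\le i\le j:t_N(c_i)\le t_N(a)\}.
\]
This depends only on $s(a)$ and on the cyclic order of the marks. By the Glivenko--Cantelli theorem, $\sup|\hat t-t_N|\to0$ in probability as $N\to\infty$ and then $j\to\infty$. It is therefore enough to show that, for fixed $j$,
\[
\delta_N:=\E[\tilde F(\hat t(e),\hat t(f),\hat t(y));\mathcal C]\longrightarrow0,
\]
where the two views are now taken in the torus.

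Let $U$ be a set of $\lfloor\sqrt N\rfloor$ vertices at mutual distances at least $\lfloor\sqrt N\rfloor$. The value of $\delta_N$ is unchanged if the first view is centred at $x\in U$ instead of $0$, the second one remaining at $u$. So we may average over $x\in U$. Write $e_x,f_x,\mathcal C_x$ for the translates.

With probability tending to $1$, the marks are distinct, none of them is an $e_x$ or an $f_x$, and the cube of the second view contains no vertex $e_x^-$. We fix $\Gamma_N$, $u$ and $A$ with these properties.

\emph{Resampling two segments.} Fix two marks $c,c'$. For a wiring in $\Omega_A$, let $H$ be the union of their two segments, and call $x\in U$ \emph{free} if $e_x,f_x\in H$. Say that two elements of $\Omega_A$ are equivalent if they differ by switches at $(e_x,f_x)$ for some free $x$. Equivalent wirings have the same segments outside $H$, hence the same $H$ and the same free vertices. So this is an equivalence relation.

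Fix a class which contains a tour, and let $\langle\cdot\rangle$ be the uniform average over it. Within the class, the segments of $c$ and $c'$ are followed by the same two marks, in one order or the other. The two resulting permutations of $A$ differ by a transposition, so only one of them is cyclic. Thus all the tours of the class visit the marks in the same order. Moreover, there is a mark $b$ such that a wiring of the class is a tour if and only if the segment of $c$ is followed by $b$.

Say that an arc \emph{leads to} $b$ if its segment is followed by $b$. For free $x$, the two arcs $a_x,a'_x$ which precede $e_x$ and $f_x$ are the same throughout the class, up to their order. Set $\eta_x=1$ if $a_x$ precedes $e_x$, and $\eta_x=-1$ otherwise. Define
\[
\alpha_x=\one_{\{s(e_x)=c\}}-\one_{\{s(f_x)=c\}},\qquad
\beta_x=\one_{\{e_x\text{ leads to }b\}}-\one_{\{f_x\text{ leads to }b\}} .
\]
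If $e_x$ and $f_x$ lie in the same segment, both vanish. Otherwise both equal $\pm1$, and they agree exactly when the wiring is a tour. Hence
\[
\alpha_x\one_{\mathrm{tour}}=\tfrac12(\alpha_x+\beta_x).
\]
When $e_x$ and $f_x$ lie in different segments, the switch at $x$ stays in the class. It changes the signs of $\alpha_x$ and $\eta_x$, and it preserves $\beta_x$. So
\begin{equation}\label{sym}
\langle\alpha_x\rangle=\langle\beta_x\eta_x\rangle=0 .
\end{equation}
For $a\in H$, let $h(a)=\langle\one_{\{s(a)=c\}}\rangle$ and $h'(a)=\langle\one_{\{a\text{ leads to }b\}}\rangle$. From \eqref{sym},
\begin{equation}\label{grad}
\big\langle\alpha_x\one_{\mathrm{tour}}\one_{\{\eta_x=\pm1\}}\big\rangle
=\tfrac14\big(\langle\beta_x\rangle\pm\langle\alpha_x\eta_x\rangle\big)
=\tfrac14\big(h'(e_x)-h'(f_x)\big)\pm\tfrac14\big(h(a_x)-h(a'_x)\big).
\end{equation}

\emph{An energy bound.} The function $h$ is constant across each connection inside $H$ which is not free and does not enter a mark. At a free $x$, \eqref{sym} gives
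\[
h(e_x)=h(f_x)=\tfrac12\big(h(a_x)+h(a'_x)\big).
\]
So the sum of $h^2$ over the two arcs drops by $\frac12(h(a_x)-h(a'_x))^2$ when we pass through $x$. These drops add up to $h(c)^2+h(c')^2=1$, minus the values of $h^2$ on the two arcs of $H$ which precede marks.

The same argument applies to $h'$ with time reversed, since \eqref{sym} also gives $h'(a_x)=h'(a'_x)$. Therefore
\[
\sum_{x\text{ free}}\big(h(a_x)-h(a'_x)\big)^2\le2,\qquad\sum_{x\text{ free}}\big(h'(e_x)-h'(f_x)\big)^2\le2 .
\]
By the Cauchy--Schwarz inequality, for either sign, the absolute values of \eqref{grad} add up to at most $\sqrt{|U|}$.

\emph{Conclusion.} By the assumption on $F$, a tour contributes to the term of index $x$ in $\delta_N$ only if $e_x$ and $f_x$ lie in two different segments, which contain none of the $y_i$. Let $c,c'$ be the marks of these segments.

Within a class for this pair, the values of $\hat t$ at the marks and outside $H$ are the same for all tours. So, on the tours with $\{s(e_x),s(f_x)\}=\{c,c'\}$, the function $\tilde F$ equals $\alpha_x$ times a constant bounded by $2\|F\|_\infty$. On the other tours of the class, $\alpha_x=0$. Moreover, for large $N$, the indicator of $\mathcal C_x$ is a function of $\eta_x$ on the class, because no other switch affects the two cubes.

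The classes have total $\nu$-measure at most $C_j$, by \eqref{marks}. Summing over the classes and over the pairs of marks, and averaging over $x\in U$, we get
\[
|\delta_N|\le\frac{4\|F\|_\infty\,j^2\,C_j}{\sqrt{|U|}}+o(1),
\]
which tends to $0$. \qed

\end{document}
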